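\documentclass[11pt,twoside]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{thm0}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\CaD}{\mathcal D}
\newcommand{\CC}{\mathcal C}
\newcommand{\CL}{\mathcal L}
\newcommand{\CN}{\mathcal N}
\newcommand{\CO}{\mathcal O}
\newcommand{\CS}{\mathcal S}
\newcommand{\CW}{\mathcal W}
\newcommand{\ka}{\mathfrak a}
\newcommand{\kg}{\mathfrak g}
\newcommand{\kh}{\mathfrak h}
\newcommand{\kl}{\mathfrak l}
\newcommand{\km}{\mathfrak m}
\newcommand{\kp}{\mathfrak p}
\newcommand{\kr}{\mathfrak r}
\newcommand{\ks}{\mathfrak s}
\newcommand{\kv}{\mathfrak v}
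\newcommand{\ky}{\mathfrak y}
\newcommand{\kz}{\mathfrak z}
\newcommand{\Ob}{\overline{\CO}}
\newcommand{\ox}{\otimes}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\GK}{GKdim}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Kirillov's conjecture beyond $GL_n$:\\ dense orbits and restrictions of finite length}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Let $G$ be a connected real reductive group, $H$ an algebraic subgroup and $\pi$ an irreducible unitary representation of $G$. The variety of the annihilator of $\pi$ is the closure of a complex nilpotent orbit $\CO_\pi$.

For the general linear group and its mirabolic subgroup, Kirillov \cite{KIRILLOV} conjectured that the restriction of $\pi$ is always irreducible. This was proved by Sahi \cite{SAHI} over $\C$ and by Baruch \cite{BARUCH} over $\R$ and $\C$. Galina and Laurent \cite{GL} then approached it through a holonomic $\CaD$-module. On the geometric side, the mirabolic subgroup has a dense orbit in every nilpotent orbit (see \cite{GS}). The orbit method therefore suggests the following extension to all $G$ and $H$.

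\medskip
{\bf Conjecture}
{\sl The restriction $\pi|_H$ is a finite sum of irreducible representations if and only if $H_\C$ has a dense orbit in $\CO_\pi$.}
\medskip

One cannot ask for irreducibility, as $SL_2(\R)$ already shows. Outside of $GL_n$, the known results concern special representations or special subgroups. Howe \cite{HOWE} and Li \cite{LI} treated the restriction of low rank representations of classical groups to certain maximal parabolic subgroups; see also He \cite{HE}. Liu, Oshima and Yu \cite{LOY} treated the parabolic subgroup of $Spin(N,1)$. For reductive $H$, restrictions of finite length are studied by Kobayashi \cite{KOB} and Kitagawa \cite{KIT}. If $H_\C$ has finitely many orbits in $\Ob_\pi$, finiteness follows from holonomicity, in the manner of Aizenbud and Gourevitch \cite{AG}. We will prove:

\begin{thm0}\label{thm:intro}
(a) For any $G$, $H$ and $\pi$, if $\pi|_H$ has finite length then $H_\C$ has a dense orbit in $\CO_\pi$.

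(b) Assume that every noncompact simple factor of $G$ has a restricted root system of type $C_n$ or $BC_n$, $n\ge1$. If one of these factors is locally $Sp(2n,\R)$ or $Sp(2n,\C)$ with $n\ge6$, assume also that $H$ is parabolic. Then the converse of (a) holds for every $\pi$.
\end{thm0}

The simple groups in (b) are those of Hermitian type, those of real rank one, $Sp(p,q)$ and $Sp(2n,\C)$. Thus the conjecture is true for all unitary representations and all algebraic subgroups of $U(p,q)$, $Sp(p,q)$, $SO^*(2n)$, $SO_0(n,1)$, $SO_0(n,2)$, $F_{4(-20)}$, $E_{6(-14)}$, $E_{7(-25)}$ and of their products. It is also true for all parabolic subgroups of the symplectic and metaplectic groups. No classification of unitary representations is used. We do not obtain the converse of (a) for the other root systems; in particular we do not reprove Baruch's theorem.

An operator commuting with $H$ defines an $H$-invariant distribution on $G$, killed by the annihilator of $\pi$. Unlike the system of \cite{GL}, this one is in general not holonomic, because the complement of the dense orbit may contain continuous families of orbits. For a maximal parabolic subgroup we show that the distribution becomes holonomic after applying a power of a semi-invariant operator, and Howe's theory of rank shows that nothing is lost in doing so. A general subgroup is reached by Mackey's method. For (a) we compute a Gelfand--Kirillov dimension by reduction modulo $p$.

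Section 1 fixes the notations and gives the precise statements. Section 2 illustrates the method on $\ks\kl_2$. Section 3 contains the results which hold for every reductive group, among them (a). Section 4 proves (b).

\section{Notations and definitions.}

\subsection{Groups and annihilators.}

By an algebraic group we mean a finite covering of a subgroup of finite index in the real points of a linear algebraic group. Subgroups and morphisms are algebraic, and groups are replaced by finite coverings whenever this is needed. For such a group $H$, we write $H_u$ for the unipotent radical, $\kh$ for the complexified Lie algebra and $H_\C$ for the corresponding connected complex group. Unitary characters of a vector group are identified with real linear forms.

Induction is unitary induction. A unitary representation has finite length if and only if its commutant is finite dimensional. This property is not affected by restriction to, or induction from, a subgroup of finite index. If $\rho$ is a unitary representation of $H$, we denote by $d_H(\rho)$ the Gelfand--Kirillov dimension of the algebra of operators defined by $U(\kh)$ on the smooth vectors of $\rho$.

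For $G$, $H$, $\pi$ as in the introduction, $I$ is the annihilator of $\pi$, $A=U(\kg)/I$, $B$ is the image of $U(\kh)$ in $A$, $\CO=\CO_\pi$, and $\mu:\kg^*\to\kh^*$ is the restriction map. We have $\GK A=\dim\CO$. The rank of $\mu|_\CO$ at a point is the dimension of the $H_\C$-orbit of that point. So $H_\C$ has a dense orbit in $\CO$ if and only if $\dim\mu(\CO)=\dim\CO$.

Let $W$ be a real symplectic vector space, possibly zero. We denote by $J(W)$ the semidirect product of $Mp(W)$ and of the Heisenberg group $W\times\R$, and by $\omega_W$ its Weil representation, on which $t\in\R$ acts by $e^{it}$.

\subsection{Hamiltonian spaces and induction.}

A Hamiltonian $H$-space is a complex symplectic variety with an action of $H_\C$ and an equivariant moment map. It is {\sl prehomogeneous} if $H_\C$ has an open orbit. We write $M\approx M'$ for the equivalence relation generated by equivariant generically \'etale rational maps compatible with the moment maps. It preserves prehomogeneity. The space $W_\C$ is a Hamiltonian $J(W)$-space, the generator of the center having moment $1$.

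If $L\subset H$ and $M$ is a Hamiltonian $L$-space with moment map $\mu_M$, we set
$$\Ind_L^HM=H_\C\times_{L_\C}\{(\xi,m)\in\kh^*\times M\mid \xi|_\kl=\mu_M(m)\}.$$
Induction in stages and the projection formula hold as for representations. If $\Ind_L^HM$ is prehomogeneous, so is $M$. We will use the two basic theorems of Mackey (see \cite{DUFLO}) with their geometric counterparts.

\medskip
(M1) Let $L\to P$ be a morphism and $S\subset P$. If the $L$-space $\Ind_S^PM$ is prehomogeneous, then $L_\C$ has an open orbit in $P_\C/S_\C$. In that case $(\Ind_S^P\rho)|_L$ is the finite sum of the $\Ind_{L_y}^L\rho$, where $y$ runs over representatives of the open $L$-orbits in $P/S$ and $L_y$ is mapped to $S$ by conjugation. For each $y$ we have $\Ind_S^PM\approx\Ind_{L_y}^LM$.

\medskip
(M2) Let $V$ be a normal abelian unipotent subgroup of $H$, $\psi$ a character of $V$ and $S$ its stabilizer. The part of a unitary representation of $H$ whose $V$-spectrum lies in $H\psi$ is of the form $\Ind_S^H\rho_\psi$, where $V$ acts on $\rho_\psi$ by $\psi$. It has the same commutant as $\rho_\psi$. Likewise the part of a Hamiltonian space lying over $H_\C\psi$ is $\approx\Ind_S^HM_\psi$, where $M_\psi$ is the reduction by $V_\C$ at $\psi$. It is prehomogeneous if and only if $M_\psi$ is.

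\subsection{Main Result}

The first two statements hold for any connected reductive group.

\begin{thm}\label{thm:gk}
For any $\pi$ and $H$ we have $d_H(\pi)=\dim\mu(\CO_\pi)$.
\end{thm}

\begin{thm}\label{thm:nec}
If $\pi|_H$ has finite length, then $d_H(\pi)=\dim\CO_\pi$.
\end{thm}

\begin{defin}
A reductive group is of {\sl class $\CC$} if each of its noncompact simple factors has restricted roots of type $C_n$ or $BC_n$, and none of them is locally $Sp(2n,\R)$ or $Sp(2n,\C)$ with $n\ge6$.
\end{defin}

For the sake of the induction, restriction and induction have to be treated together.

\begin{thm}\label{thm:main}
Let $L\subset H$ be algebraic groups, $G$ a connected group of class $\CC$, $\sigma$ an irreducible unitary representation of $G$ and $L\to G\times J(W)$ a morphism. If $\Ind_L^H(\CO_\sigma\times W_\C)$ is prehomogeneous, then $\Ind_L^H(\sigma\ox\omega_W)$ has finite length.
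\end{thm}

\begin{thm}\label{thm:par}
Let $G$ be simple with restricted roots of type $C_n$ or $BC_n$, and let $P$ be a parabolic subgroup. If $P_\C$ has a dense orbit in $\CO_\pi$, then $\pi|_P$ has finite length.
\end{thm}

\begin{proof}[Proof of theorem \ref{thm:intro}]
Theorems \ref{thm:gk} and \ref{thm:nec} give (a). If $G$ is of class $\CC$, (b) is theorem \ref{thm:main} with $L=H$ and $W=0$. If $H$ is parabolic, we apply theorem \ref{thm:par} to each noncompact simple factor.
\end{proof}

\section{Example: the $\ks\kl_2$-case}

Let $G=SL_2(\R)$, with the usual basis $(e,h,f)$ of $\kg$. Let $\kh$ be spanned by $e$ and $h$, and let $\pi$ be nontrivial. Then $\Ob$ is the cone $h^2+4ef=0$. The map $\mu$ is an isomorphism over $\{e\neq0\}$ and contracts the line $\{e=h=0\}$. Correspondingly, the Casimir relation $4ef=\lambda+2h-h^2$ gives $A[e^{-1}]=B[e^{-1}]$.

This equality says nothing about the vectors fixed by $\exp(\R e)$. They are excluded by a separate argument, Moore's theorem \cite{MOORE}. What remains is a sum of copies of the two representations $L^2(\R_\pm)$ of the affine group of the line. A principal series contains both, so the restriction has length two and the commutant contains the sign of $-i\pi(e)$.

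In general we will follow the same two steps: algebraic finiteness after inverting a semi-invariant element, and absence of spectrum on its zero set. But here there are only finitely many orbits, and this is not typical. Let $X\subset W$ be a nonzero isotropic subspace which is not Lagrangian, and let $H\subset Sp(W)$ be the group of elements which preserve $X$ and act trivially on $X^\perp/X$. It is transitive on the complement of $X^\perp$ and has infinitely many orbits in $X^\perp$.

\section{General results on restriction to algebraic subgroups.}

No assumption on the root system is made in this section.

\subsection{Reduction modulo $p$.}

Passing to graded algebras gives only $d_H(\pi)\ge\dim\mu(\CO)$. To get the equality we compare $p$-centers, a technique used for other questions on enveloping algebras, for instance in \cite{PREMET2}.

\begin{proof}[Proof of theorem \ref{thm:gk}]
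The center of $\kg$ acts by scalars, so we may assume that $\kg$ is semisimple. Choose a finitely generated subring $\Lambda\subset\C$ over which are defined the groups $H_\C\subset G_\C$, generators of $I$, and a weight $\lambda$ representing the infinitesimal character. We get a $\Lambda$-form $A_\Lambda$ of $A$. Let $B_\Lambda$ be the image of $U(\kh_\Lambda)$ in it.

Filter $A_\Lambda$ by the submodules $U_n(\kg_\Lambda)B_\Lambda$. The graded module is cyclic over the enveloping algebra of $\kh_\Lambda\ltimes(\kg_\Lambda/\kh_\Lambda)$. By generic freeness \cite[\S9.4]{MR}, it is free over $\Lambda$ after inverting one element. Then $B_\Lambda$ is a direct summand of $A_\Lambda$, so that $B_k=B_\Lambda\ox k$ embeds in $A_k=A_\Lambda\ox k$ for any field $k$ over $\Lambda$.

In the same way we may assume that the graded algebras of $A_\Lambda$ and $B_\Lambda$ for their standard filtrations are free. After a further localization, for every such $k$ we have $\GK B_k=\GK B$, the variety of $\gr A_k$ is the reduction $\Ob_k$ of $\Ob$, and $\dim\mu(\Ob_k)=\dim\mu(\Ob)$.

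There are morphisms $\Lambda\to\F_p$ for infinitely many primes $p$. Take one with $p$ large, and $k=\overline{\F}_p$. The algebra $A_k$ is a finite module over the $p$-center, generated by the elements $x^p-x^{[p]}$. Its support $Y$ is a $G_k$-stable subvariety of the Frobenius twist of $\kg_k^*$, whose asymptotic cone is the twist of $\Ob_k$. By Veldkamp's description of the center \cite{VELD}, the invariant polynomials take on $Y$ their values at $\lambda^p-\lambda$. But $\lambda^p-\lambda=0$, since $\lambda$ has coordinates in $\F_p$. Thus $Y$ is a union of nilpotent orbits. It is a cone, hence equal to the twist of $\Ob_k$.

As $\kh$ is algebraic, $\kh_k$ is a restricted subalgebra. So the $p$-center of $U(\kh_k)$ lies in that of $U(\kg_k)$, and its image in $A_k$ has spectrum $\overline{\mu(Y)}$. The algebra $B_k\subset A_k$ is finite over this image. Therefore $\GK B_k=\dim\mu(Y)=\dim\mu(\CO)$.
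\end{proof}

\subsection{Reduction to a stabilizer.}

\begin{defin}
Let $\rho$ be a unitary representation of $H$. An {\sl $H$-algebra} on $\rho$ is a pair $(A,E)$ such that:
\begin{itemize}
\item $E$ is a smooth Fr\'echet $H$-module of moderate growth, embedded continuously and densely in the space of $\rho$;
\item $A$ is an algebra of continuous operators on $E$, which contains the image of $U(\kh)$ and is stable under formal adjoints;
\item $H$ normalizes $A$, and $A$ is a union of finite dimensional algebraic $H$-modules.
\end{itemize}
\end{defin}

The basic example is $(U(\kg)/I,\pi^\infty)$. Let $V,\psi,S,\rho_\psi$ be as in (M2), with $H$ connected. Assume that the orbit $Y=H\psi$ is an open subset of the support of the spectral measure of $V$. Smooth vectors of $\Ind_S^H\rho_\psi$ are smooth functions on $H$ \cite{POULSEN}. Evaluation at $1$ thus gives a continuous map $\eps$ from $E$ to the space of $\rho_\psi$, whose image $E_\psi$ is dense. We give $E_\psi$ the quotient topology and we set
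$$A_\psi=\{c\in\mathrm{End}\,E_\psi\mid c\,\eps=\eps a\ \text{ for some }a\in A\}.$$
It contains the image $B_\psi$ of $U(\ks)$. Let $\km\subset S(\kv)$ be the maximal ideal of $\psi$.

\begin{lem}\label{lem:fibre}
(i) $(A_\psi,E_\psi)$ is an $S$-algebra on $\rho_\psi$. Every $a\in A$ with $a\km\subset\km A$ induces an element of $A_\psi$.

(ii) There are a smooth affine variety $Y_0$ of dimension $\dim Y$ and a morphism of algebras $A\to\CaD(Y_0)\ox A_\psi$ with the following property. If $\ka_\psi$ is an ideal of $A_\psi$ and $\ka$ is the inverse image of $\CaD(Y_0)\ox\ka_\psi$, then $\eps(\ka E)\subset\ka_\psi E_\psi$.

(iii) $d_H(\Ind_S^H\rho_\psi)=2\dim Y+d_S(\rho_\psi)$.
\end{lem}

\begin{proof}
Choose affine functions $y_i\in\km$ which are coordinates on $Y$ near $\psi$, and a local section $s$ of $H\to Y$, algebraic on an \'etale neighborhood $Y_0$. To $v\in E$ corresponds a smooth $E_\psi$-valued function $v(y)$. It is $\eps(s(y)^{-1}v)$ multiplied by a half-density factor, chosen so that the spectral measure of $(v,w)$ is $\langle v(y),w(y)\rangle\,dy$ near $\psi$. The algebra $U(\kh)$ acts on these functions through $\CaD(Y_0)\ox B_\psi$. Since $E$ is stable under the $y_i$, every $E_\psi$-valued finite jet at $0$ comes from $E$.

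Let $a\in A$. For $x$ in the Lie algebra of $V$, $e^xae^{-x}=\sum x^\alpha a_\alpha$ is a polynomial in $x$. Hence
$$\langle e^xav,w\rangle=\sum x^\alpha\langle e^xv,a_\alpha^*w\rangle .$$
Taking Fourier transforms, we find differential operators $D_\alpha$ in $y$ such that
\begin{equation}\label{eq:dens}
\langle (av)(y),w(y)\rangle=\sum D_\alpha\langle v(y),(a_\alpha^*w)(y)\rangle .
\end{equation}
So $(av)(0)$ depends only on a finite jet of $v$. That is, $\eps a=\sum_{|\beta|\le m}c_\beta\,\eps\,\partial^\beta$ for unique operators $c_\beta$ on $E_\psi$.

By induction on $|\beta|$ we have $\eps\,\partial^\beta\in\eps\,U(\kh)$. If $|\beta|=m$, then $\beta!\,c_\beta\,\eps=\eps ay^\beta$, so $c_\beta\in A_\psi$. Subtracting these terms and lowering $m$, we see that all the $c_\beta$ are in $A_\psi$. If $a\km\subset\km A$, then $\eps a$ vanishes on $\km E$, so $c_\beta=0$ for $\beta\ne0$.

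Suppose that $\eps a=c\,\eps$. Take $y=0$ in (\ref{eq:dens}) and choose $v$ with a constant jet of high order. We get $\langle c\,v(0),w(0)\rangle=\langle v(0),\eps(a'w)\rangle$ for some $a'\in A$. So $a'$ induces an adjoint of $c$. The other conditions pass to quotients, which proves (i).

Apply the formula for $\eps a$ to $\Ad(s(y)^{-1})a$, which is an element of $\C[Y_0]\ox A$. It shows that $a$ acts on the functions $v(y)$ by an element of $\CaD(Y_0)\ox A_\psi$. This element is unique because the jets are arbitrary. This gives (ii), and the inequality $\le$ in (iii).

For the other inequality, filter $\CaD(Y_0)\ox B_\psi$ by giving degree $-1$ to $y_i$, degree $1$ to $\partial_i$ and degree $0$ to $B_\psi$. The image of $U(\kh)$ contains the $y_i$ and elements $X_i$ with leading terms $\partial_i$. If we subtract from $x\in\ks$ a suitable combination of $1$ and of the $y_iX_j$, we get an element with leading term $\rho_\psi(x)$. So the graded algebra of the image contains the tensor product of $B_\psi$ with a Weyl algebra on $\dim Y$ variables.
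\end{proof}

\subsection{Necessity of a dense orbit.}

\begin{prop}\label{prop:nec}
Let $\rho\ne0$ be of finite length and let $(A,E)$ be an $H$-algebra on $\rho$. There is a two-sided ideal $\ka$ of $A$ such that $\ka E$ is not dense in $E$ and $\GK A/\ka\le d_H(\rho)$.
\end{prop}

\begin{proof}
We may assume $H$ connected, and we argue by induction on $\dim H$. Let $V\neq1$ be a normal abelian unipotent subgroup. Its spectral measure is carried by finitely many orbits, and one of maximal dimension, say $H\psi$, is open in the support. By (M2) and lemma \ref{lem:fibre}, it is enough to prove the proposition for $(A_\psi,E_\psi)$ and the quotient of $S^0$ by the kernel of the linear form $\psi$. This group has smaller dimension, unless $V$ is central of dimension one and $\psi\ne0$.

So we may assume that every such $V$ is central of dimension one and acts by a nontrivial character. Then $U=H_u$ is trivial or is a Heisenberg group $W\times\R$ \cite[4.6.2]{DIX}. Write $H=R\ltimes U$ and $\rho=\omega_W\ox\Sigma$, where $\Sigma$ is a representation of finite length of the reductive group $R$. The action of $U$ on $A$ is locally unipotent. Hence $A$ is the tensor product of the Weyl algebra of $W$ and of the algebra of invariants $A^U$. Likewise $d_H(\rho)=\dim W+d_R(\Sigma)$.

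Let $K$ be a maximal compact subgroup of $R$, $\Sigma_K$ the space of $K$-finite vectors, and $\gamma\in\omega_W$ a Gaussian which is an eigenvector of $K$. The projection onto $\gamma\ox\Sigma$ is given by a Schwartz function on $U$. So it preserves $E$ and commutes with $A^U$. As $E$ is dense and the $K$-types of $\Sigma$ have finite multiplicities, $E$ contains $\gamma\ox\Sigma_K$. The algebra $A^U$ preserves this subspace because it consists of $K$-finite elements. It acts faithfully on it, because the $U$-translates of $\gamma\ox\Sigma_K$ span a dense subspace and the elements of $A$ have adjoints.

Thus $A^U$ embeds in the algebra of $\ad\kr$-finite endomorphisms of $\Sigma_K$. This algebra is a Harish-Chandra bimodule killed on both sides by an ideal of finite codimension in the center of $U(\kr)$. It is admissible, since $\Hom_\kr(F\ox\Sigma_K,\Sigma_K)$ is finite dimensional for every finite dimensional $F$. So it is finitely generated as a left $U(\kr)$-module, and $\GK A^U\le d_R(\Sigma)$. We may take $\ka=0$.
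\end{proof}

\begin{proof}[Proof of theorem \ref{thm:nec}]
If $\ka$ is a nonzero ideal of $U(\kg)/I$, then $\ka\pi^\infty$ is nonzero and $G$-stable, hence dense in $\pi^\infty$. So proposition \ref{prop:nec} gives $\dim\CO\le d_H(\pi)$. The opposite inequality is clear.
\end{proof}

\subsection{A holonomic system.}

Suppose that the real Lie algebra of $H$ contains an element $h$ such that $\kg=\bigoplus_{j=-2}^2\kg(j)$, where $\kg(j)$ is the eigenspace of $\ad h$ for the eigenvalue $j$. Suppose also that $\kg(2)\subset\kh$. Let $b\in S(\kg(2))$ be homogeneous of degree $\delta$. The case $h=0$, $b=1$ is allowed.

We say that $b$ is {\sl injective on $\pi$} if the set $\{b=0\}$ is negligible for the spectral measure of the abelian group $\exp\kg(2)_\R$. Then the powers of $\pi(b)$ and of its adjoint are injective with dense range. The subscript $b$ will mean that $b$ is inverted.

\begin{thm}\label{thm:hol}
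Assume that $b$ is injective on $\pi$ and that $\mu:\Ob_b\to\kh^*_b$ is a finite map. Then $\pi|_H$ has finite length, and each of its constituents $\tau$ satisfies $d_H(\tau)=\dim\CO$.
\end{thm}

\begin{proof}
{\sl 1) A submodule with isotropic variety.} Let $\CN$ be the $A$-bimodule generated by an element $u$ with the relations $xu=ux$ for $x\in\kh$. We view it as a $U(\kg\oplus\kg)$-module. Its associated variety lies in
$$\Xi=\{(X,X')\in\Ob\times\Ob\mid\mu(X)=\mu(X')\}.$$
Let $\mathcal F$ be the flag variety of $\kg\oplus\kg$ and $\kappa:T^*\mathcal F\to\kg^*\times\kg^*$ the Springer map. Let $\CL$ be the Beilinson--Bernstein localization of $\CN$ at a dominant parameter. Then $\Gamma$ is exact, $\Gamma(\CL)=\CN$ and $\Ch(\CL)\subset\kappa^{-1}(\Xi)$.

If $\CO'$ and $\CO''$ are nilpotent orbits, the finiteness of $\mu$ gives
$$\dim\big(\Xi_b\cap(\CO'\times\CO'')\big)\le\min(\dim\CO',\dim\CO'').$$
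The fibers of $\kappa$ over $\CO'\times\CO''$ have dimension $\dim\mathcal F-\frac12(\dim\CO'+\dim\CO'')$. So the part of $\Ch(\CL)$ where $b\ne0$ has dimension at most $\dim\mathcal F$.

Let $\CL_0$ be the largest holonomic submodule of $\CL$ and $\CN_0=\Gamma(\CL_0)$. By the purity theorem of Gabber and Kashiwara \cite{BJORK}, all the components of $\Ch(\CL/\CL_0)$ have dimension greater than $\dim\mathcal F$. Hence they lie in $\{b=0\}$. The variety of a module of global sections is contained in the image under $\kappa$ of the characteristic variety \cite{BB}. So $b$ vanishes on the variety of $\CN/\CN_0$, and for some $N$
$$b^Nu\in U_{N\delta-1}(\kg\oplus\kg)\,u+\CN_0 .$$
Now $b^Nu$ has weight $2N\delta$ for $\ad h$, while the weights of $U_{N\delta-1}(\kg\oplus\kg)u$ are at most $2N\delta-2$. Therefore $b^Nu\in\CN_0$.

On the inverse image of an orbit under $\kappa$, the symplectic form of $T^*\mathcal F$ restricts to the pull-back of the form of the orbit. As $\Ch(\CL_0)$ is Lagrangian, the variety of $\CN_0$ meets each $\CO'\times\CO'$ in an isotropic set. This set has dimension at most $\dim\CO'$.

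\medskip
{\sl 2) Finite length.} The algebra $U(\kg\oplus\kg)$ acts on $G$ by left and right derivations, so the annihilator of $b^Nu$ defines a system of differential equations on $G$. Its characteristic variety consists of points $(g,X)$ such that $(X,gX)$ is in the variety of $\CN_0$. For $X\in\CO'$ these points form a set of dimension at most $\dim\CO'+(\dim G-\dim\CO')$. The system is thus holonomic.

If $T$ is a bounded operator commuting with $H$, the distribution $f\mapsto\tr(T\pi(f))$ satisfies the relations which define $\CN$. So
$$\Theta_T(f)=\tr\big(T\,\pi(f)\,\pi(b)^N\big)$$
is a solution of our system, which does not depend on $T$. Let $K$ be a maximal compact subgroup of $G$. By Kashiwara's constructibility theorem \cite{KASH}, the germs of solutions along $K$ form a finite dimensional space.

Suppose that $\Theta_T$ vanishes near $K$, and let $p,p'$ be the projections onto two $K$-types. The analytic function $g\mapsto\tr(p\,\pi(b)^NT\,p'\pi(g))$ vanishes near $K$, hence everywhere. So $p\,\pi(b)^NT\,p'=0$ for all $p,p'$, and $T=0$ because $b$ is injective. The commutant is therefore finite dimensional.

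\medskip
{\sl 3) Size of the constituents.} As $\ad b$ is locally nilpotent, we can form $B_b\subset A_b$. Give degree $2-j$ to $\kg(j)$. This defines the Kazhdan filtration of $A$. It is nonnegative and $b$ has degree $0$. It has the same graded algebra as the usual filtration, since $I$ is stable under $\ad h$. Hence $\gr(A_b)=(\gr A)_b$ is finite over $S(\kh)_b$, and $A_b$ is a finitely generated left $B_b$-module.

Let $J\subset B$ be the annihilator of $\tau$ and suppose that $\GK B/J<\dim\CO$. Inverting a regular locally $\ad$-nilpotent element does not change the Gelfand--Kirillov dimension \cite[Ch.~4]{KL}, so $\GK B_b/J_b<\GK A$. The bimodule $A_b/JA_b$ is finitely generated on the left over $B_b/J_b$. By \cite[Ch.~5]{KL}, its right annihilator $I_1\subset A$ satisfies $\GK A/I_1\le\GK B_b/J_b$. Thus $I_1\neq0$.

If $a\in I_1$, then $a\in JA_b$, so $b^ma\in JA$ for some $m$. Let $p_\tau$ be the projection onto $\tau$. For $v\in\pi^\infty$ we get $\tau(b)^mp_\tau av=0$, hence $p_\tau av=0$. But $I_1\pi^\infty$ is dense, a contradiction.
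\end{proof}

The finiteness of $\mu$ will come from the following lemma.

\begin{lem}\label{lem:finite}
Let $R$ be reductive, $M$ an irreducible affine $R_\C$-variety and $\nu:M\to\kr^*$ an equivariant map. If $M$ has a dense orbit $\widetilde\Omega$ which is a finite covering of its image $\Omega$, then $\nu$ is finite.
\end{lem}

\begin{proof}
The boundary of $\Omega$ is a finite union of even dimensional orbits, so it has codimension at least two. The normalization of $\overline\Omega$ in the field $\C(\widetilde\Omega)$ therefore contains $\widetilde\Omega$ with a complement of codimension at least two. So $\C[\widetilde\Omega]$ is finite over $\C[\overline\Omega]$, and it contains $\C[M]$.
\end{proof}

An open orbit in a Hamiltonian space is always a finite covering of its image under the moment map. So the lemma and theorem \ref{thm:hol} with $b=1$ show that {\sl if $H$ is reductive and has a dense orbit in $\CO_\pi$, then $\pi|_H$ has finite length.} Compare \cite[\S4]{KIT}.

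\section{The $C_n$ and $BC_n$ cases}

\subsection{Main proof}

Until \S\ref{sec:proof}, $G$ is simple and its restricted roots are $\pm e_i\pm e_j$, $\pm2e_i$ and possibly $\pm e_i$, for $1\le i,j\le n$. Let $h_k$ be defined by $e_i(h_k)=1$ for $i\le k$ and $e_i(h_k)=0$ for $i>k$. The nonnegative eigenspaces of $\ad h_k$ define a parabolic subgroup $P_k=L_kN_k$. The groups $P_1,\dots,P_n$ are the standard maximal parabolic subgroups.

The reductive input of the proof is the following.

\begin{prop}\label{prop:max}
Assume that $\pi$ is not trivial and that $(P_k)_\C$ has a dense orbit in $\CO_\pi$. Then $\pi|_{P_k}$ is a finite sum of representations $\Ind_S^{P_k}(\sigma\ox\omega_W)$. For each of them:

(1) $S^0$ acts through a morphism $S^0\to R\times J(W)$, where $R$ is connected reductive with $\dim R<\dim G$, and $\sigma$ is a representation of $R$ of finite length;

(2) $\CO_\pi\approx\Ind_S^{P_k}(\CO_{\sigma'}\times W_\C)$ for every constituent $\sigma'$ of $\sigma$;

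(3) if $G$ is of class $\CC$, so is $R$.
\end{prop}

Property (2) is the one which allows us to iterate: no constituent is smaller than the geometry predicts.

\subsection{Maximal parabolic subgroups}\label{sec:maxpar}

Fix $r$ and grade $\kg$ by $h_r$. Let $\kz_r=\kg(2)$, and let $Z_r$ be the corresponding abelian normal subgroup of $P_r$. We identify $\kz_r^*$ with $\kg(-2)$ and we set
$$b_r(f)=\det\big((\ad f)^2:\kg(2)\to\kg(-2)\big).$$
This is a semi-invariant of $P_r$ in $S(\kz_r)$. We have $b_r(f)\ne0$ if and only if $f$ belongs to an $\ks\kl_2$-triple $(e,h_r,f)$. Such elements exist: take the sum of nonzero real root vectors for $-2e_1,\dots,-2e_r$. They form one orbit of $(L_r)_\C$, and the real ones form finitely many open $L_r$-orbits.

Let $\psi=f$ be a real point with $b_r(\psi)\ne0$. Its stabilizer $R_\psi$ in $L_r$ is the centralizer of the triple, so it is reductive. The space $W_\psi=\kg(1)_\R$ is symplectic for the form $\psi([x,y])$. If $b_r$ is injective on $\pi$, then (M2) and the Stone--von Neumann theorem give
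\begin{equation}\label{eq:fj}
\pi|_{P_r}=\bigoplus_\psi\Ind_{R_\psi N_r}^{P_r}(\Sigma_\psi\ox\omega_{W_\psi}).
\end{equation}
The sum is finite and $\Sigma_\psi$ is a unitary representation of $R_\psi$.

Let $\CS=f+\kg^e$ be the Slodowy slice and $\nu:\CS\to\kr_\psi^*$ the restriction map. The fiber of $\kg^*\to\kz_r^*$ at $\psi$ is isomorphic to $(N_r)_\C\times\CS$ \cite{GG}. In the same way the fiber of $\kp_r^*\to\kz_r^*$ is $(N_r)_\C\times\kr_\psi^*$. So over $\{b_r\ne0\}$, the map $\kg^*\to\kp_r^*$ is a map of homogeneous bundles which is $\nu$ on the fibers. If $b_r$ does not vanish on $\CO$, then
\begin{equation}\label{eq:fjgeo}
\CO\approx\Ind_{R_\psi N_r}^{P_r}\big((\CO\cap\CS)\times(W_\psi)_\C\big).
\end{equation}

\begin{lem}\label{lem:class}
If $G$ is of class $\CC$, so is $R_\psi$.
\end{lem}

\begin{proof}
The real rank of $R_\psi$ is less than $n$, which settles the case $n\le2$. For $n\geq3$, the classical groups give locally, up to central tori and with $a+b=r$:
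$$\begin{array}{ll}
SU(p,q): & U(a,b)\times U(p-r,q-r)\\
Sp(p,q): & SO^*(2r)\times Sp(p-r,q-r)\\
SO^*(2m): & Sp(a,b)\times SO^*(2m-4r)\\
Sp(2n,\R): & O(a,b)\times Sp(2n-2r,\R)\\
Sp(2n,\C): & O(r,\C)\times Sp(2n-2r,\C).
\end{array}$$
In the last two lines $r\le n\le5$, and orthogonal groups in at most five variables are of class $\CC$. The only other group is $E_{7(-25)}$. For $r=1$, $R_\psi$ is locally $SO(10,2)$. For $r=2$, its simple factors embed locally in $SO(9,1)$ or $SL_2(\R)$. For $r=3$ it is a form of $F_4$ of real rank at most two, hence at most one.
\end{proof}

Let $G_r$ be the group generated by the root groups whose roots involve only $e_{r+1},\dots,e_n$. It is normal in $L_r$, and simple if $r<n$. It centralizes $\kg(\pm2)$, so it lies in every $R_\psi$.

Now let $k>r$, $t=h_k-h_r\in\kg_r$ and $P'=P_r\cap P_k$. Decompose $W_\psi=\ky^-\oplus W_0\oplus\ky^+$ according to the eigenvalues $-1,0,1$ of $\ad t$. Then
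$$\kz_k=\kz_r\oplus\ky^+_\C\oplus\kz',\qquad \kz'\subset\kg_r .$$
Set $S'=(R_\psi\cap P_k)\exp(W_0\oplus\ky^+)Z_r$. Since $P'G_r=P_r$, the group $P'$ is transitive on $P_r/R_\psi N_r$. Realize $\omega_{W_\psi}$ by induction with respect to the isotropic subspace $\ky^+$. Then (\ref{eq:fj}) and (\ref{eq:fjgeo}) become
\begin{equation}\label{eq:two}
\pi|_{P'}=\bigoplus_\psi\Ind_{S'}^{P'}(\Sigma_\psi\ox\omega_{W_0}),\qquad
\CO\approx\Ind_{S'}^{P'}\big((\CO\cap\CS)\times(W_0)_\C\big).
\end{equation}
On $\Sigma_\psi\ox\omega_{W_0}$, the algebra $\kz_r$ acts by $\psi$, the space $\ky^+$ acts by zero, and $\kz'$ acts only on the factor $\Sigma_\psi$.

\subsection{Rank}

The next lemma is Howe's theorem on the purity of rank \cite{HOWE}; see also \cite{LI,SALM}. We recall the argument because we need its last assertion.

\begin{lem}\label{lem:rank}
Let $\pi$ be nontrivial. Then $b_1$ is injective on $\pi$. If $b_r$ is injective and $r<n$, then either $b_{r+1}$ is injective, or $G_r$ acts trivially on all the $\Sigma_\psi$ of (\ref{eq:fj}).
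\end{lem}

\begin{proof}
We use Moore's theorem \cite{MOORE}: in a unitary representation of a connected simple group, a vector fixed by a nontrivial unipotent subgroup is fixed by the whole group. The only real zero of $b_1$ is $0$, so $b_1$ is injective.

Apply (\ref{eq:two}) with $k=r+1$. Then $\kz'$ is the root space of $2e_{r+1}$. The spectrum of $Z_{r+1}$ on the inducing representation consists of points $(\psi,0,c)$. If $c\neq0$ then $b_{r+1}(\psi,0,c)\ne0$, as we see by adding two commuting triples. If $c=0$ the point is fixed by $t$, while $b_{r+1}$ has a nonzero weight for $t$, so $b_{r+1}$ vanishes there.

The spectral subspace of $\{b_{r+1}=0\}$ is thus obtained by replacing $\Sigma_\psi$ by its $\kz'$-invariants. By Moore's theorem these are its $G_r$-invariants, which are stable under $R_\psi$. By (\ref{eq:fj}) the spectral subspace is stable under $P_r$. It is also stable under $P_{r+1}$, and these two groups generate $G$. So it is zero or the whole space.
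\end{proof}

\subsection{Proof of proposition \ref{prop:max}}

Let $r\le k$ be the largest integer such that $b_1,\dots,b_r$ are injective on $\pi$. Then $b_r$ does not vanish on $\CO$. Otherwise a power of $b_r$ would be the symbol of a weight vector of $I$. No term of lower order has such a high weight, so this power would itself lie in $I$. We may therefore use (\ref{eq:fj}) and (\ref{eq:fjgeo}).

\medskip
{\sl First case: $r=k$.} By (\ref{eq:fjgeo}), each component of $\CO\cap\CS$ has a dense orbit under $(R_\psi)_\C$. By transversality, $\Ob\cap\CS$ is the closure of $\CO\cap\CS$. Lemma \ref{lem:finite} shows that $\nu$ is finite on $\Ob\cap\CS$. So $\Ob\to\kp_k^*$ is finite over $\{b_k\ne0\}$, and theorem \ref{thm:hol} applies. Hence each $\Sigma_\psi$ has finite length.

Let $\sigma'$ be a constituent of $\Sigma_\psi$ for $R=R_\psi^0$. Lemma \ref{lem:fibre} (iii) and the second assertion of theorem \ref{thm:hol} give $2\dim\kz_k+\dim W_\psi+\dim\CO_{\sigma'}=\dim\CO$, that is
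\begin{equation}\label{eq:dim}
\dim\CO_{\sigma'}=\dim(\CO\cap\CS).
\end{equation}

To locate $\CO_{\sigma'}$ we use the finite $W$-algebra $\CW=(U(\kg)/\km U(\kg))^{N_k}$, where $\km\subset S(\kz_k)$ is the ideal of $\psi$. We need three known facts about its Kazhdan filtration:
\begin{itemize}
\item $\gr\CW=\C[\CS]$ \cite{GG};
\item if $x_\omega$ is the quadratic expression in $W_\psi$ by which $x\in\kr_\psi$ acts on $\omega_{W_\psi}$, then $x\mapsto x-x_\omega$ maps $\kr_\psi$ into $\CW$, and the symbol of the image is $x\circ\nu$ \cite{PREMET};
\item the ideal $I_\dagger$ of $\CW$ formed by the classes of elements of $I$ has variety $\Ob\cap\CS$ \cite{GINZ}.
\end{itemize}
Thus $\CW/I_\dagger$ is a finitely generated $U(\kr_\psi)$-module with variety $\nu(\Ob\cap\CS)$. By lemma \ref{lem:fibre} (i), it acts on a dense subspace of $\Sigma_\psi\ox\omega_{W_\psi}$, and $x-x_\omega$ acts there by $\Sigma_\psi(x)\ox1$. So the kernel of $U(\kr_\psi)\to\CW/I_\dagger$ annihilates $\sigma'$, and $\CO_{\sigma'}\subset\nu(\Ob\cap\CS)$.

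By (\ref{eq:dim}), $\CO_{\sigma'}$ is the image of an open orbit of $\CO\cap\CS$. Then (\ref{eq:fjgeo}) gives (2), with $S=R_\psi N_k$, and lemma \ref{lem:class} gives (3).

\medskip
{\sl Second case: $r<k$.} By lemma \ref{lem:rank}, $G_r$ acts trivially on every $\Sigma_\psi$. For $x\in\kg_r$, the coefficients of $x_\omega$ are regular functions of $\psi$ on $\{b_r\ne0\}$. So for $m$ large, $b_r^m(x-x_\omega)$ is an element of $U(\kp_r)$ which annihilates $\pi$. Its Kazhdan symbol vanishes on $\CO$, which means that $x\circ\nu=0$ on $\CO\cap\CS$. Hence $G_r$ acts trivially on $\CO\cap\CS$ as well.

Extend $\psi$ by zero to $\kz_k$, and let $S$ be its stabilizer in $P_k$. Let $\ky''$ be the sum of the root spaces of the $e_j-e_i$ with $i\le r<j\le k$. Then $\kp_k=\kp'\oplus\ky''$ and $\ky''$ fixes $\psi$. So $\ks=\ks'\oplus\ky''$, and $P'\psi$ is open in $P_k\psi$. By (\ref{eq:two}) and (M2),
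$$\pi|_{P_k}=\bigoplus\Ind_S^{P_k}\rho_\psi,\qquad\CO\approx\Ind_S^{P_k}M_\psi ,$$
where the sum is finite. The restrictions of $\rho_\psi$ and $M_\psi$ to $S'$ are $\Sigma_\psi\ox\omega_{W_0}$ and $(\CO\cap\CS)\times(W_0)_\C$.

The eigenvalues of $\ad t$ on $\ks$ are nonnegative, and the eigenvalue on $\ky''$ is $1$. So $\ks=\ks_0\ltimes\ks_{>0}$ with $\ks_0\subset\ks'$. The element $t$ acts trivially on $\rho_\psi$ and on $M_\psi$. By Mautner's lemma, $\ks_{>0}$ acts trivially on $\rho_\psi$. Its moment map on $M_\psi$ is zero, since it has nonzero weights. So $S^0$ acts on both through a morphism to $(R_\psi^0/G_r)\times J(W_0)$.

By hypothesis and (M2), $M_\psi$ is prehomogeneous. Hence so is the $R_\psi$-space $\CO\cap\CS$, and $(P_r)_\C$ has a dense orbit in $\CO$. The first case, applied to $P_r$, shows that $\Sigma_\psi$ has finite length and that $\CO_{\sigma'}\approx\CO\cap\CS$ for each constituent $\sigma'$. This gives (1) and (2), and lemma \ref{lem:class} gives (3).\qed

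\subsection{Proof of the main theorem}\label{sec:proof}

We prove theorem \ref{thm:main} by induction on $\dim H$. The treatment of the unipotent radical follows the usual scheme of Mackey's method for algebraic groups \cite{DUFLO}; the point is to carry the Hamiltonian space along.

Write $\omega=\sigma\ox\omega_W$ and $M=\CO_\sigma\times W_\C$. We may assume $H$ connected. We may also replace $L$ by $L^0$ at any moment, since $\Ind_L^H\omega$ is contained in $\Ind_{L^0}^H\omega$. We assume that $G$ is a product of simple groups and of a torus, and we discard the factors on which $\sigma$ is trivial.

\medskip
{\sl 1) Reduction of $L$.} Suppose that $L_u$ has a nontrivial image in a simple factor $G'$ of $G$. By the Borel--Tits theorem, the image of $L$ lies in a maximal parabolic subgroup $P$ of $G'$. As $M$ is prehomogeneous, $P_\C$ has a dense orbit in the corresponding factor of $\CO_\sigma$.

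We apply proposition \ref{prop:max}, then (M1) and the projection formula. They split $\Ind_L^H\omega$ into finitely many representations, each contained in a finite sum of representations of the kind considered in the theorem. In these $H$ is unchanged, $G'$ is replaced by a smaller group of class $\CC$, and $W$ is enlarged. By (2), their Hamiltonian spaces are all $\approx\Ind_L^HM$.

Suppose next that the linear action of $L$ on $W$ preserves an isotropic subspace $X\ne0$. On the stabilizer of $X$ in $J(W)$, the representation $\omega_W$ and the space $W_\C$ are induced from $\omega_{X^\perp/X}$ and $(X^\perp/X)_\C$. So (M1) replaces $W$ by $X^\perp/X$ without changing $G$.

Each of these two operations lowers $(\dim G,\dim W)$ in the lexicographic order. So we may assume that neither applies. Then $L_u$ is trivial in $G$. By the Borel--Tits theorem for $Sp(W)$, it maps into the Heisenberg group of $W$.

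\medskip
{\sl 2) Abelian normal subgroups.} Let $V\ne1$ be a normal abelian unipotent subgroup of $H$. The group $V\cap L$ acts on $W$ by translations along an $L$-stable isotropic subspace, which must be zero. So it acts on $\omega$ by a character.

Let $Y$ be the affine space of the extensions of this character to $V$. Then $\Ind_L^{LV}\omega=L^2(Y)\ox\omega$, where $V$ acts by multiplication. Similarly the moment map of $V$ sends $\Ind_L^{LV}M$ onto $Y_\C$. This space is prehomogeneous, so $L$ has an open orbit in $Y$. By (M2), $\Ind_L^{LV}\omega$ is the finite sum of the $\Ind_{L_\psi V}^{LV}(\omega\ox\psi)$ over representatives $\psi$ of the open orbits. For each of them $\Ind_L^{LV}M\approx\Ind_{L_\psi V}^{LV}M$, where $V$ is mapped to the center of $J(W)$ by $\psi$.

So we may assume that $V\subset L$ acts by a character $\psi$. By (M2) we may replace $H$ by the stabilizer of $\psi$, and then divide by the kernel of the linear form $\psi$. This lowers $\dim H$, unless $V$ is central of dimension one and $\psi\neq0$. In that case $Y$ was a point and $L$ has not been modified. So we are left with the cases where $U=H_u$ is trivial, or is a Heisenberg group $W_U\times Z$ whose center $Z$ lies in $L$ and acts by a nontrivial character.

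\medskip
{\sl 3) Heisenberg radical.} In the second case, write $H=R\ltimes U$. Then $\Ind_L^H\omega=\omega_{W_U}\ox\Sigma$ and $\Ind_L^HM=(W_U)_\C\times M'$. The representation $\Sigma$ of $R$ has the same commutant as $\Ind_L^H\omega$, and $M'$ is a prehomogeneous $R$-space. They are obtained by tensoring with $\overline{\omega}_{W_U}$, or multiplying by $\overline W_U$, and reducing by $U$. Here $\overline W_U$ is $W_U$ with the opposite form.

The group $Z$ maps trivially to $J(W\oplus\overline W_U)$. So $(L\cap U)/Z$ acts on $W\oplus\overline W_U$ freely, by translations along an $L$-stable isotropic subspace $X$. It acts trivially on $\sigma$. The reduction of a Weil representation along $X$ is the Weil representation of $W'=X^\perp/X$. With $L'=L/(L\cap U)\subset R$, we get
$$\Sigma=\Ind_{L'}^R(\sigma\ox\omega_{W'}),\qquad M'=\Ind_{L'}^R(\CO_\sigma\times W'_\C).$$
The induction hypothesis applies to $R$.

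\medskip
{\sl 4) Reductive $H$.} Identify $\kh$ with $\kh^*$ by the trace form $q$ of a faithful algebraic representation. The invariant function $q$ is constant on the moment image of the prehomogeneous space $\Ind_L^HM$. This image contains $\xi+\kl^\perp$ whenever $\xi|_\kl\in\mu_M(M)$. Hence $\kl^\perp$ is isotropic, that is $\kl^\perp\subset\kl$, and $\mu_M$ vanishes on $\kl^\perp$.

The radical of the trace form on the algebraic Lie algebra $\kl$ is $\kl_u$. So $\kl^\perp=\kl_u$, and $\kl=\kl_u^\perp$ contains a Borel subalgebra. Thus $L$ has finite index in a parabolic subgroup. Moreover $L_u$ acts trivially on $\omega$, since it is trivial in $G$ and its moment map on $W_\C$ is zero.

A Levi subgroup of $L$ is mapped, after conjugation, into the reductive group $G\times Mp(W)$. For this group $\omega$ is a sum of at most two irreducible representations, whose nilpotent orbit is $\approx M$. The Levi subgroup has a dense orbit in it. By the consequence of lemma \ref{lem:finite} stated at the end of section 3, $\omega|_L$ has finite length. Parabolic induction preserves finite length by Harish-Chandra's theorem. This ends the proof.\qed

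\subsection{The symplectic case}

It remains to prove theorem \ref{thm:par}. It is not already contained in theorem \ref{thm:main} only when $G$ is symplectic, but the argument is uniform. We use induction on $n$.

Let $P\neq G$ be standard, $\pi$ nontrivial, and $k$ the smallest index such that $P\subset P_k$. Up to finite index, $P$ is generated by $N_k$, the centralizer of $G_k$ in $L_k$, and a parabolic subgroup $Q$ of $G_k$. In particular $PG_k=P_k$.

Assertions (1) and (2) of proposition \ref{prop:max} do not require $G$ to be of class $\CC$. Consider a summand $\Ind_S^{P_k}(\sigma\ox\omega_W)$ of $\pi|_{P_k}$. By construction, $S$ is the stabilizer of a character of $Z_k$ and contains $G_kN_k$. The group $N_k$ acts trivially on $\sigma$ and irreducibly on $\omega_W$. So $P$ is transitive on $P_k/S$. By (M2), the commutant of $P$ on this summand is the commutant of $S\cap P$ on $\sigma$.

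If we are in the second case of the proof of proposition \ref{prop:max}, $G_k$ acts trivially on $\sigma$, and this commutant is finite dimensional. In the first case, $R$ is locally a product $R'\times G_k$ and $R\cap P$ is locally $R'\times Q$. Let $\sigma_1\ox\sigma_2$ be a constituent of $\sigma$. By (2) and (M2), $Q_\C$ has a dense orbit in $\CO_{\sigma_2}$. By induction $\sigma_2|_Q$ has finite length, hence so does $\sigma_1\ox\sigma_2$ on $R'\times Q$.\qed

\begin{rem}
The bound $n\le5$ in the definition of the class $\CC$ is used only in lemma \ref{lem:class}. For $n\ge6$ the groups $R_\psi$ may have orthogonal factors of real rank at least three, for which we do not have proposition \ref{prop:max}. When $H$ is parabolic these factors lie in $R'$ and are never restricted.
\end{rem}

\end{document}
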